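# The three-dimensional Muskat problem is well posed in the critical Sobolev space $H^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stable two-phase Muskat equation in three dimensions, with equal viscosities and no surface tension, is locally well posed for every initial interface in the critical space $H^2(\mathbb R^2)$. The slope may be unbounded. Uniqueness holds in all of $C([0,T];H^2)$, and solutions are smooth for positive times. The solution is global if $\|D^2f_0\|_{L^2}$ is below an absolute constant. Breakdown in finite time forces a fixed amount of $|D^2f|^2$ to concentrate on arbitrarily small discs.

## 1. Introduction

Consider two fluids of equal viscosity in a porous medium filling $\mathbb R^3$, with the heavier one below the graph of $f(t,\cdot)$. After normalization, $f$ solves [9]
$$
\partial_tf=N(f),\qquad N(f)(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R^2}\frac{\alpha\cdot(\nabla f(x+\alpha)-\nabla f(x))}{\big(|\alpha|^2+(f(x+\alpha)-f(x))^2\big)^{3/2}}\,d\alpha. \tag{1}
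$$
The scaling $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$ preserves (1) and $\|D^2f\|_{L^2}$. Functions in $H^2(\mathbb R^2)$ can have unbounded gradient, and the parabolicity of (1) degenerates where the gradient is large.

### Previous results

Local well-posedness holds in $H^s$ for $s>2$ (Nguyen–Pausader [13]). For one-dimensional interfaces, Alazard and Nguyen [3] reached the critical space $H^{3/2}(\mathbb R)$. For (1), the best results at the level of $H^2$ are the following.

- Gancedo and Lazar [11] proved global well-posedness for Lipschitz data with $\|f_0\|_{\dot H^2}\le c(1+\|\nabla f_0\|_\infty^2)^{-3/2}$.
- Alazard and Nguyen [4] proved local well-posedness for large data in $W^{1,\infty}\cap\dot H^2$.
- They also treated bounded non-Lipschitz data under the extra assumption $|\xi|^2\log^{3/8}(2+|\xi|)\,\hat f_0\in L^2$, with global existence when this norm is small [4].

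The other critical theories for (1), including [5, 6, 7, 8, 12], assume bounded slope. See [1] for a recent account. The endpoint $H^2(\mathbb R^2)$ was left open in [4], whose authors write of extending [3] to three dimensions that "it is not certain that this is possible". We prove that it is.

### New results

We allow more general behavior at infinity than $H^2$. Write $\|\cdot\|_p$ for the $L^p(\mathbb R^2)$ norm and set
$$
Y=\{f\in C(\mathbb R^2):[f]<\infty\},\qquad [f]=\|\nabla f\|_4+\|D^2f\|_2 .
$$
Since $\|\nabla f\|_4^2\le C\|f\|_\infty\|D^2f\|_2$, we have $H^2\subset L^\infty\cap\dot H^2\subset Y$. In particular, $Y$ contains all the data treated in [4].

Let $\Lambda=(-\Delta)^{1/2}$ and $P_t=e^{-t\Lambda}$. By Lemma 1 below, $N(f)=-\Lambda f+R(f)$ with $R:Y\to L^2$ locally Lipschitz. A **solution** on $[0,T]$ with datum $f_0\in Y$ is a function $f(t)=P_tf_0+h(t)$ such that
$$
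h\in C([0,T];H^2)\cap C^1([0,T];L^2),\qquad \partial_th+\Lambda h=R(f),\qquad h(0)=0 .
$$
For $f_0\in H^2$, this says exactly that $f\in C([0,T];H^2)$ solves (1) in distributions and $f(0)=f_0$.

**Theorem A (large data).** Let $f_0\in Y$.

1. There are $T^*\in(0,\infty]$ and a solution $f$ on $[0,T^*)$ such that every solution with datum $f_0$ is a restriction of $f$. Moreover, $D^2f\in C((0,T^*);H^m)$ for all $m$.
2. If $T<T^*$ and $[f_0^n-f_0]\to0$, then the solutions $f^n$ exist on $[0,T]$ for large $n$, and $h^n\to h$ in $C([0,T];H^2)$.

In particular, (1) is locally well posed in $H^2(\mathbb R^2)$, with unconditional uniqueness and a continuous flow map.

In the next two theorems, $\varepsilon_*>0$ and $c>0$ are absolute constants.

**Theorem B (small data).** If $f_0\in Y$ and $\|D^2f_0\|_2<\varepsilon_*$, then $T^*=\infty$ and
$$
\|D^2f(t)\|_2^2+c\int_0^t\!\!\iint\frac{|D^2f(s,x)-D^2f(s,y)|^2\,dx\,dy\,ds}{\big(|x-y|^2+|f(s,x)-f(s,y)|^2\big)^{3/2}}\le\|D^2f_0\|_2^2 . \tag{2}
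$$
If two such data differ by an $L^2$ function, the $L^2$ distance between their solutions is nonincreasing.

**Theorem C (concentration at breakdown).** If $f_0\in L^\infty\cap\dot H^2$ and $T^*<\infty$, then for every $r>0$,
$$
\limsup_{t\uparrow T^*}\ \sup_{x\in\mathbb R^2}\|D^2f(t)\|_{L^2(B(x,r))}\ge\varepsilon_* .
$$

### Method

We follow the strategy that Alazard, Lazar and Nguyen [2] used for Steinerberger's equation for roots of polynomials, a degenerate parabolic equation in $H^{1/2}(\mathbb S^1)$. After symmetrizing, they bound the errors by the degenerate dissipation itself. Moving its weight from one point to another costs only increments of the solution (see also [3]). They handle large data by comparison with the heat regularization of the datum.

For (1), the weight also depends on direction. We overcome this by writing the equation in an antisymmetric form. In that form, each error associated with two points $x,y$ is controlled by oscillations along the segment $[x,y]$. The estimate can then be proved one line at a time, as in the Calderón–Zygmund method of rotations. On each line, the trace theorem gives $\nabla f$ the same critical regularity $\dot H^{1/2}\subset\mathrm{BMO}$ as in [2].

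**Notation.** We put $y=x+\alpha$, $\delta u=u(y)-u(x)$, $\langle a\rangle=(1+a^2)^{1/2}$ and $H^\infty=\bigcap_mH^m$. Let
$$
k(\alpha,s)=\tfrac1{2\pi}(|\alpha|^2+s^2)^{-3/2},\qquad k_0=k(\alpha,0).
$$
The symbols $k,k',k'',k^{(j)}$ denote this function and its $s$-derivatives at $s=\delta f$. Double integrals are taken in $dx\,d\alpha$, and $(\cdot,\cdot)$ is the $L^2$ inner product. Norms of vectors and tensors are Euclidean.

## 2. Structure of the equation

The part of (1) with kernel $k_0$ is $-\Lambda f$, a sum of Riesz transforms of $\nabla f$. Thus
$$
R(f)=\int\alpha\cdot\delta\nabla f\,(k-k_0)\,d\alpha=\frac1{2\pi}\int\frac{\alpha\cdot\delta\nabla f}{|\alpha|^3}\,G\Big(\frac{\delta f}{|\alpha|}\Big)d\alpha,\qquad G(a)=\langle a\rangle^{-3}-1 .
$$

**Lemma 1.** If $[f_1],[f_2]\le A$, then $\|R(f_1)-R(f_2)\|_2\le C_A[f_1-f_2]$.

*Proof.* Norms are taken in $x$. The inequality $\|u\|_4^2\le C\|u\|_2\|\nabla u\|_2$ and Morrey's inequality give
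$$
\|\delta\nabla f\|_4\le C\min(1,|\alpha|^{1/2})[f],\qquad \|\delta f\|_4\le|\alpha|[f],\qquad\|\delta f\|_\infty\le C|\alpha|^{1/2}[f].
$$
Since $|G'(a)|\le3\min(1,|a|)$,
$$
\big\|G(\delta f_1/|\alpha|)-G(\delta f_2/|\alpha|)\big\|_4\le C_A\min(1,|\alpha|^{-1/2})[f_1-f_2].
$$
Also $G(0)=0$. By Hölder's inequality, the difference of the two integrands has $L^2_x$ norm at most $C_A\min(|\alpha|^{-3/2},|\alpha|^{-5/2})[f_1-f_2]$. This is integrable in $\alpha$. ∎

The space $C_c^\infty$ is dense in $Y$ for the seminorm $[\cdot]$. Indeed, take $\chi(x/\rho)(f-c_\rho)$, where $\chi$ is a standard cutoff and $c_\rho$ is the mean of $f$ on $\{\rho<|x|<2\rho\}$. The Poincaré and Hölder inequalities on this annulus show that the cutoff errors tend to zero as $\rho\to\infty$. Then mollify. If $f$ is bounded, one may take $c_\rho=0$, so the approximations do not increase $\|f\|_\infty$.

For the rest of this section, $f\in H^\infty$. Define
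$$
Eu=\delta u-\alpha\cdot\nabla u(x),\qquad Qu=2\delta u-\alpha\cdot(\nabla u(x)+\nabla u(y)).
$$
Note that $Qu$ changes sign when $x$ and $y$ are exchanged.

**Lemma 2.** We have
$$
N(f)=\mathrm{p.v.}\!\int Ef\,k\,d\alpha=\mathrm{p.v.}\!\int Qf\,k\,d\alpha. \tag{3}
$$

*Proof.* The first formula is well known (see [11]). Both follow from $\int(\delta f-\alpha\cdot\nabla f(y))k\,d\alpha=0$. To prove this, write $\alpha=\rho\theta$ and $a(\rho)=\delta f/\rho$. Then $\delta f-\alpha\cdot\nabla f(y)=-\rho^2a'(\rho)$, with $a(0)=\theta\cdot\nabla f(x)$ and $a(\infty)=0$. The integral equals
$$
-\frac1{2\pi}\int_{\mathbb S^1}\!\int_0^\infty\frac{a'}{\langle a\rangle^3}\,d\rho\,d\theta=\frac1{2\pi}\int_{\mathbb S^1}\frac{\theta\cdot\nabla f(x)}{\langle\theta\cdot\nabla f(x)\rangle}\,d\theta=0 .\qquad∎
$$

These formulas may be differentiated under the integral, in $x$ or with respect to $f$. The part with kernel $k_0$ is the linear operator $-\Lambda$. The remaining integrand and its derivatives are $O(\min(|\alpha|^{-1},|\alpha|^{-4}))$ in $L^2_x\cap L^\infty_x$.

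In particular, the linearization $L_fg=\frac d{d\tau}N(f+\tau g)|_{\tau=0}$ is
$$
L_fg=\mathrm{p.v.}\!\int\big(Eg\,k+Ef\,k'\,\delta g\big)\,d\alpha. \tag{4}
$$
It acts componentwise on vector-valued functions.

**Lemma 3.** Let $p\in\{2,4\}$ and $\Phi(\xi)=|\xi|^p/p$. For vector-valued $u\in H^\infty$,
$$
\int\Phi'(u)\cdot L_fu\,dx=-\iint(k+Ef\,k')\,\mathcal B,\qquad \mathcal B=\Phi(u(y))-\Phi(u(x))-\Phi'(u(x))\cdot\delta u .
$$

*Proof.* Formula (4) gives a pointwise identity of Córdoba–Córdoba type:
$$
L_f(\Phi(u))-\Phi'(u)\cdot L_fu=\int(k+Ef\,k')\,\mathcal B\,d\alpha .
$$
It remains to show that $\int L_fg\,dx=0$ for $g=\Phi(u)\in H^\infty\cap W^{2,1}$. Differentiating the formula for $R$ gives
$$
L_fg=-\Lambda g+\int\alpha\cdot\nabla_x\big[(k-k_0)\delta g\big]\,d\alpha .
$$
The integrand has $L^1_x$ norm $O(\min(|\alpha|^{-1},|\alpha|^{-4}))$, and its integral in $x$ vanishes. The second-difference formula for $\Lambda$ shows that $\Lambda g\in L^1$ and $\int\Lambda g=0$. ∎

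Differentiating the second formula in (3) gives, for any multi-index $\beta\ne0$,
$$
\partial^\beta N(f)=L_f\partial^\beta f+\int q_\beta\,d\alpha .
$$
Here $q_\beta$ is a linear combination of terms
$$
Q(\partial^{\beta_0}f)\,k^{(j)}\prod_{i=1}^j\delta\partial^{\beta_i}f,\qquad j\ge1,\quad\sum_{i=0}^j\beta_i=\beta,\quad\beta_1,\dots,\beta_j\ne0. \tag{5}
$$
The term with $j=1$ and $\beta_0=0$ is omitted, since it belongs to $L_f\partial^\beta f$. So $q_\beta=0$ when $|\beta|=1$.

Exchanging $x$ and $y$ multiplies $k^{(j)}$ by $(-1)^j$. Every term (5) is therefore antisymmetric, and for $\varphi\in L^2$,
$$
(\varphi,\partial^\beta N(f))=(\varphi,L_f\partial^\beta f)-\frac12\iint\delta\varphi\,q_\beta . \tag{6}
$$

Define the oscillation of $u$ along $[x,y]$ by
$$
\mathcal Ou=\int_0^1\big(|u(x+\tau\alpha)-u(x)|+|u(x+\tau\alpha)-u(y)|\big)\,d\tau ,
$$
and put
$$
\Psi=\mathcal O(\nabla f)+\mathcal O(\nabla f)^2 .
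$$
We have $|k^{(j)}|\le C_j|\alpha|^{-j}k$ and
$$
|\delta u|\le\mathcal Ou,\qquad|Eu|,\,|Qu|\le|\alpha|\,\mathcal O(\nabla u),\qquad|Qu|\le|\alpha|^2\,\mathcal O(D^2u).
$$
For the last bound, set $\phi(\tau)=u(x+\tau\alpha)$ and use $Qu=\int_0^1(1-2\tau)(\phi''(\tau)-\phi''(0))\,d\tau$.

For second derivatives, the remainder is
$$
q_{ij}=\big(Q(\partial_if)\,\delta\partial_jf+Q(\partial_jf)\,\delta\partial_if\big)k'+Qf\,\delta\partial_if\,\delta\partial_jf\,k''.
$$
Consequently,
$$
|Ef\,k'|\le C\,\mathcal O(\nabla f)\,k,\qquad|q_{ij}|\le C\,\mathcal O(D^2f)\,\Psi\,k. \tag{7}
$$
The constants are absolute, and both bounds retain the full degenerate kernel $k$.

## 3. A weighted inequality along lines

The natural dissipation is
$$
\mathcal D_f(u)=\iint|\delta u|^2\,k .
$$
For a line segment $I$, let $u_I$ be the mean of $u$ on $I$, and let $V_u(I)=|I|^{-1}\int_I|u-u_I|^2$. For $f\in H^\infty$, set
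$$
\omega_f(r)=\sup_{|I|\le r}V_{\nabla f}(I)^{1/2},\qquad\eta_f=\omega_f(1+\omega_f)^4,\qquad\Gamma_f(r)=\int_1^\infty\eta_f(\tau r)\,\tau^{-3/2}\,d\tau .
$$
The supremum is over all segments in $\mathbb R^2$ of length at most $r$.

**Proposition 4.** There is an absolute constant $C$ such that, for all $f\in H^\infty$ and all continuous vector-valued $u$,
$$
\iint(\mathcal Ou)^2\,\Psi\,k\le C\iint\Gamma_f(|\alpha|)\,|\delta u|^2\,k .
$$

*Proof.* We drop the subscript $f$.

**Step 1: reduction to a line.** Write $\alpha=\ell\theta$ and $x=z\theta^\perp+s\theta$. Fix $(\theta,z)$ and identify the corresponding line with $\mathbb R$. Let $b$ be the restriction of $\nabla f$ to this line, and let $I=[s,s+\ell]$. Since $\delta f/\ell=\theta\cdot b_I$,
$$
k\,dx\,d\alpha=\frac1{2\pi}\,w_I\,\frac{dI}{|I|^2}\,dz\,d\theta,\qquad w_I=\langle\theta\cdot b_I\rangle^{-3},\quad dI=ds\,d\ell .
$$
It therefore suffices to prove
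$$
\int(\mathcal Ou(I))^2\,\Psi(I)\,w_I\frac{dI}{|I|^2}\le C\int\Gamma(|J|)\,|\delta_Ju|^2\,w_J\frac{dJ}{|J|^2}, \tag{8}
$$
where $\delta_Ju$ is the difference of the values of $u$ at the endpoints of $J$.

We use two elementary facts. For every constant vector $a$,
$$
\mathcal Ou(I)\le\frac2{|I|}\int_I|u-a|+|u(s)-a|+|u(s+\ell)-a|. \tag{9}
$$
If $J\subset I$, then $|u_J-u_I|^2\le(|I|/|J|)V_u(I)$. Apply the second fact to $b$ along a chain of nested intervals with successive length ratios at most two. This gives
$$
\Big(\frac1{|J|}\int_J|b-b_I|^2\Big)^{1/2}\le C\,\omega(|I|)\Big(1+\log\frac{|I|}{|J|}\Big),\qquad J\subset I. \tag{10}
$$

**Step 2: decomposition of $\mathcal Ou$.** For $n\ge0$, let $\ell_n=2^{-n}\ell$, and set $I_n^-=[s,s+\ell_n]$ and $I_n^+=[s+\ell-\ell_n,s+\ell]$. Telescoping the means gives
$$
|u(s)-u_I|\le\sqrt2\sum_{n\ge0}V_u(I_n^-)^{1/2},
$$
and likewise at the other endpoint. Also, $V_u(I')=|I'|^{-2}\int_{J\subset I'}|\delta_Ju|^2\,dJ$ for every interval $I'$. By (9) and Cauchy–Schwarz,
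$$
(\mathcal Ou(I))^2\le C\sum_\pm\sum_{n\ge0}\frac{(1+n)^2}{\ell_n^2}\int_{J\subset I_n^\pm}|\delta_Ju|^2\,dJ. \tag{11}
$$

**Step 3: moving the weight.** Fix $J$, $\ell$, $n$ and a sign. The set of $s$ for which $J\subset I_n^\pm$ is empty unless $\ell_n\ge|J|$. In that case it lies in an interval $S$ of length $\ell_n$. Put $\lambda=1+\log(\ell/|J|)$, so that $1+n\le C\lambda$.

For these $s$, (10) and the inequality $\langle a\rangle\le\langle a'\rangle(1+|a-a'|)$ give
$$
w_I\le C(1+\omega(\ell))^3\lambda^3\,w_J. \tag{12}
$$

Next, let $\widehat I=\bigcup_{s\in S}[s,s+\ell]$. Its length is at most $2\ell$. Apply (9) to $b$ with $a=b_{\widehat I}$. The first term is at most $C\omega(2\ell)$. To average the other two terms over $s$, use (10) for $S\subset\widehat I$ and for $S+\ell\subset\widehat I$. We obtain
$$
\int_S\big(\mathcal Ob([s,s+\ell])\big)^2ds\le C\ell_n(1+n)^2\omega(2\ell)^2 .
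$$
By Cauchy–Schwarz,
$$
\int_S\Psi([s,s+\ell])\,ds\le C\ell_n\lambda^2\,\omega(2\ell)(1+\omega(2\ell)). \tag{13}
$$

**Step 4: summation.** Insert (11) into the left side of (8) and use Tonelli's theorem. By (12) and (13), the coefficient of $|\delta_Ju|^2\,dJ$ is at most
$$
Cw_J\int_{|J|}^\infty\lambda^7\eta(2\ell)\Big(\sum_{n:\,\ell_n\ge|J|}\frac1{\ell_n}\Big)\frac{d\ell}{\ell^2}.
$$
The sum is at most $2/|J|$. Substituting $\ell=\tau|J|$, the coefficient is at most
$$
\frac{Cw_J}{|J|^2}\int_1^\infty(1+\log\tau)^7\,\eta(2\tau|J|)\frac{d\tau}{\tau^2}\le\frac{Cw_J}{|J|^2}\,\Gamma(|J|).
$$
This proves (8). ∎

We now relate $\omega_f$ to the Hessian. Define
$$
e_f(r)=\sup_x\|D^2f\|_{L^2(B(x,r))},\qquad e_f(\infty)=\|D^2f\|_2 .
$$
Let $I$ be a segment with midpoint $x$, and let $B=B(x,|I|)$. The trace and Poincaré inequalities, after scaling, give
$$
\frac1{|I|}\int_I|\nabla f-(\nabla f)_B|^2\le C_0^2\int_B|D^2f|^2, \tag{14}
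$$
where $C_0\ge1$ is absolute. Hence $\omega_f(r)\le C_0e_f(r)$ for $0<r\le\infty$.

Let $\varepsilon\in(0,1/C_0)$ be a constant to be fixed. For $M\ge1$ and $0<r\le\infty$, call $f\in H^\infty$ **$(M,r)$-flat** if
$$
e_f(r)\le\varepsilon\quad\text{and}\quad\omega_f(\infty)\le M .
$$
The second condition holds whenever $C_0\|D^2f\|_2\le M$.

For such $f$,
$$
\Gamma_f(\ell)\le C\varepsilon+CM^5\min\big(1,(\ell/r)^{1/2}\big).
$$
Thus $\Gamma_f(\ell)\le C\varepsilon$ for $\ell\le\ell_*:=r\varepsilon^2M^{-10}$. Moreover, $\iint_{|\alpha|>\ell_*}|\delta u|^2k\le4\ell_*^{-1}\|u\|_2^2$. Proposition 4 now yields, for continuous $u\in L^2$,
$$
\iint(\mathcal Ou)^2\,\Psi\,k\le C\varepsilon\,\mathcal D_f(u)+\frac{CM^{15}}{\varepsilon^2r}\|u\|_2^2. \tag{15}
$$
Here $C$ is independent of $\varepsilon$, and the last term is absent when $r=\infty$.

## 4. Energy inequalities

For $p\in\{2,4\}$, put $W(\xi)=|\xi|^{p/2-1}\xi$.

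**Proposition 5.** There are absolute constants $\varepsilon,c,C>0$ with the following property. Let $f$ be $(M,r)$-flat, and set $\kappa=CM^{15}/r$ and $Z=D^2f$. Then, for $p\in\{2,4\}$ and vector-valued $u\in H^\infty$,
$$
\int|u|^{p-2}u\cdot L_fu\le-c\,\mathcal D_f(W(u))+\kappa\|u\|_p^p, \tag{16}
$$
$$
\int|Z|^{p-2}Z\cdot D^2N(f)\le-c\,\mathcal D_f(W(Z))+\kappa\|Z\|_p^p. \tag{17}
$$

*Proof.* We use the elementary comparisons
$$
\Phi(\zeta)-\Phi(\xi)-\Phi'(\xi)\cdot(\zeta-\xi)\approx(|\xi|+|\zeta|)^{p-2}|\zeta-\xi|^2\approx|W(\zeta)-W(\xi)|^2
$$
and $|\Phi'(\zeta)-\Phi'(\xi)|\le C(|\xi|+|\zeta|)^{p-2}|\zeta-\xi|$.

Let $U=W(u)$. It is continuous and lies in $H^1$, so $\mathcal D_f(U)<\infty$. Lemma 3 and (7) give
$$
\int\Phi'(u)\cdot L_fu\le-c_1\mathcal D_f(U)+C\iint(\mathcal OU)^2\,\Psi\,k. \tag{18}
$$

For (17), take $u=Z$. By (6) and (7), the additional term is at most
$$
C\iint|\delta\Phi'(Z)|\,\mathcal OZ\,\Psi\,k .
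$$
We claim that $|\delta\Phi'(Z)|\,\mathcal OZ\le C(\mathcal OU)^2$. By symmetry, assume $|Z(x)|\ge|Z(y)|$. Put $a=|Z(x)|^{p/2-1}$, with $a=1$ if $p=2$. For every $x'$,
$$
a|Z(x')-Z(x)|\le C|U(x')-U(x)|.
$$
Since $\mathcal OZ\le2\int_0^1|Z(x+\tau\alpha)-Z(x)|\,d\tau+|\delta Z|$, it follows that $a\,\mathcal OZ\le C\,\mathcal OU$. Together with $|\delta\Phi'(Z)|\le Ca^2\,\mathcal OZ$, this proves the claim.

So the left side of (17) also obeys the bound in (18). Apply (15) to $U$, note that $\|U\|_2^2=\|u\|_p^p$, and choose $\varepsilon$ small enough to absorb $C\varepsilon\mathcal D_f(U)$. ∎

From now on $\varepsilon$ is fixed, and $\varepsilon_*=\varepsilon/2$.

**Corollary 6.** Let $f_1,f_2\in Y$ satisfy $g=f_1-f_2\in H^2$. Suppose $e_{f_i}(r)<\varepsilon$ and $C_0\|D^2f_i\|_2<M$ for $i=1,2$. Then
$$
\big(-\Lambda g+R(f_1)-R(f_2),\,g\big)\le\kappa\|g\|_2^2 .
$$

*Proof.* By density and Lemma 1, we may assume $f_2,g\in C_c^\infty$. The hypotheses are convex, so $f_2+\tau g$ is $(M,r)$-flat for $0\le\tau\le1$. Write $N(f_1)-N(f_2)=\int_0^1L_{f_2+\tau g}\,g\,d\tau$ and apply (16) with $p=2$. ∎

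Higher derivatives will be needed only once the slope is known to be Hölder continuous.

**Lemma 7.** Let $f\in H^\infty$ satisfy $\|\nabla f\|_{W^{1,4}}\le A$. Let $m\ge2$ and $u=D^mf$. Then
$$
(u,D^mN(f))\le-c_{m,A}\|u\|_{H^{1/2}}^2+C_{m,A}\|u\|_2^2 .
$$

*Proof.* Constants depend on $m$ and $A$. Put $F=\nabla f$. By Morrey's inequality, $F$ is bounded in $L^\infty\cap C^{1/2}$. By (7), the kernel $k+Ef\,k'$ is at least $c|\alpha|^{-3}$ for small $|\alpha|$, and it is $O(|\alpha|^{-3})$ everywhere. Lemma 3 gives the desired bound for $(u,L_fu)$.

Consider a term $q$ of the form (5) with $|\beta|=m$. Set $l_i=|\beta_i|$ for $0\le i<j$, and $l_j=|\beta_j|-1$. These numbers sum to $n=m-1$. Let $p_i=2n/l_i\in[2,\infty]$, and define
$$
X_i=\sup_{|\alpha'|\le|\alpha|}\big\|D^{l_i}\big(F(\cdot+\alpha')-F\big)\big\|_{p_i}.
$$
Then $\|Q(\partial^{\beta_0}f)\|_{p_0}\le C|\alpha|X_0$ and $\|\delta\partial^{\beta_j}f\|_{p_j}\le X_j$. For $0<i<j$, we have $\|\delta\partial^{\beta_i}f\|_{p_i}\le|\alpha|\|D^{l_i}F\|_{p_i}$. By Hölder's inequality,
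$$
\|q\|_{L^2_x}\le C|\alpha|^{-3}X_0X_j\prod_{0<i<j}\|D^{l_i}F\|_{p_i}.
$$

Apply the Gagliardo–Nirenberg inequality $\|D^lv\|_{2n/l}\le C\|v\|_\infty^{1-l/n}\|D^nv\|_2^{l/n}$ to $v=F$ and to $v=F(\cdot+\alpha')-F$. In the second case,
$$
\|v\|_\infty\le C\min(1,|\alpha|^{1/2}),\qquad\|D^nv\|_2\le C\min\big(\|u\|_2,|\alpha|^{1/2}\|u\|_{H^{1/2}}\big).
$$
It follows that $\|q\|_{L^2_x}\le C|\alpha|^{-3}\min(\|u\|_2,|\alpha|\|u\|_{H^{1/2}})$. Splitting the integral at $|\alpha|=\rho$ gives
$$
\iint|\delta u||q|\le C\rho^{1/2}\|u\|_{H^{1/2}}^2+C\rho^{-1}\|u\|_2^2 .
$$
Choose $\rho$ small and use (6). ∎

## 5. Uniform estimates for smooth solutions

The existence of smooth solutions and the maximum principle are classical [9, 10]. We include a short proof of the form we need.

**Lemma 8.** For $f_0\in H^\infty$, there is a solution $f\in C^1([0,T^\sharp);H^\infty)$ with $\|f(t)\|_\infty\le\|f_0\|_\infty$. Either $T^\sharp=\infty$, or $\|\nabla f(t)\|_{W^{1,4}}$ is unbounded on $[0,T^\sharp)$.

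*Proof.* Let $\Pi_n$ be the Fourier projection onto $\{|\xi|\le n\}$. By Lemma 1,
$$
\partial_tf_n=\Pi_nN(f_n),\qquad f_n(0)=\Pi_nf_0,
$$
is a locally Lipschitz ODE in $\Pi_nL^2$. Lemmas 1 and 7 bound $f_n$ in $H^3$ on a time interval depending only on $\|f_0\|_{H^3}$. Lemma 7 then bounds every $H^m$ norm on that interval.

The $H^3$ bound gives $e_{f_n}(r)\le Cr^{1/2}$, so Corollary 6 applies for small $r$. For $n'>n$, it gives
$$
\tfrac d{dt}\|f_n-f_{n'}\|_2^2\le C\|f_n-f_{n'}\|_2^2+C/n,
$$
where the last term comes from the projections. By interpolation, $f_n$ converges in every $C_tH^m$ to a solution.

If $\|\nabla f\|_{W^{1,4}}$ stays bounded on a finite interval, Lemma 7 bounds $\|D^2f\|_2$ and $\|D^3f\|_2$. Lemma 1 then bounds $\|f\|_2$, so the solution can be continued.

At a maximum point of $f(t)$ we have $Ef=\delta f\le0$, so $N(f)\le0$ by (3). Minima are treated in the same way. This gives the maximum principle. ∎

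**Lemma 9.** Let $f\in C^1([0,T];H^\infty)$ be a solution that is $(M,r)$-flat at every time. Then each of
$$
e^{-\kappa t}\|\nabla f(t)\|_4,\qquad e^{-\kappa t}\|D^2f(t)\|_2,\qquad e^{-\kappa t}\|D^2f(t)\|_4
$$
is nonincreasing, and
$$
\|D^2f(t)\|_2^2+2c\int_0^t\mathcal D_f(D^2f)\,ds\le e^{2\kappa t}\|D^2f_0\|_2^2. \tag{19}
$$
For $0<\tau\le T$ and $m\ge3$,
$$
\sup_{\tau\le t\le T}\|D^mf(t)\|_2\le C_{m,\tau}. \tag{20}
$$
The constant $C_{m,\tau}$ depends only on $m$, $\tau$ and upper bounds for $\kappa$, $T$ and $[f_0]$.

*Proof.* Since $\partial_t\nabla f=L_f\nabla f$, everything except (20) follows from Proposition 5.

Write $Z=D^2f$. We have $k\ge\langle\|\nabla f\|_\infty\rangle^{-3}k_0$ and $\|\nabla f\|_\infty^2\le C\|\nabla f\|_4\|Z\|_4$. The embedding $\dot H^{1/2}\subset L^4$ then gives
$$
\mathcal D_f(Z)\ge\frac{c\,\|Z\|_4^2}{(1+\|\nabla f\|_4\|Z\|_4)^{3/2}} .
$$
By (19), there is $t_0\in(0,\tau/2)$ at which $\mathcal D_f(Z)\le C/\tau$. Since $2>3/2$, this bounds $\|Z(t_0)\|_4$. The monotonicity just proved bounds $\|\nabla f\|_{W^{1,4}}$ on $[\tau/2,T]$.

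On that interval, apply Lemma 7 and interpolate $\dot H^m$ between $\dot H^2$ and $\dot H^{m+1/2}$. For $X=\|D^mf\|_2^2$, we get
$$
X'\le CX-cX^{1+\nu},\qquad\nu=1/(2m-4).
$$
Hence $X(t)\le C\big(1+(t-\tau/2)^{-1/\nu}\big)$, which proves (20). ∎

By Lemmas 8 and 9, a smooth solution cannot break down in finite time while it remains $(M,r)$-flat for fixed $M$ and $r$. We next show that flatness persists for a time depending on the profile of the datum. As in [2], we compare with the heat regularization of the datum.

**Lemma 10.** Let $f_*\in Y$ and $\mathcal U=\{f_0\in Y:[f_0-f_*]<\varepsilon/100\}$. There are $T,r,A,C>0$ such that, for all $f_0\in\mathcal U\cap H^\infty$, the smooth solution exists on $[0,T]$ and satisfies
$$
[f(t)]\le A,\qquad e_{f(t)}(r)\le\varepsilon/2, \tag{21}
$$
$$
\|D^2(f(t)-f_0)\|_2\le2\|D^2(f_0-e^{\mu\Delta}f_0)\|_2+C\sqrt{t/\mu}\qquad(0<\mu\le1). \tag{22}
$$
It also satisfies (20), uniformly in $f_0$.

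*Proof.* Choose $r$ with $e_{f_*}(r)\le\varepsilon/8$, and set $M=1+C_0(\|D^2f_*\|_2+\varepsilon)$. Let $v=f-f_0$. Consider an interval $[0,T_1]\subset[0,1]\cap[0,T^\sharp)$ on which
$$
\|D^2v\|_2\le\varepsilon/4. \tag{23}
$$
On this interval, $e_f(r)\le\varepsilon/8+\varepsilon/100+\varepsilon/4<\varepsilon/2$, and $f$ is $(M,r)$-flat. Lemma 9 gives (21) and
$$
\|D^2f(t)\|_2^2-\|D^2f_0\|_2^2\le Ct .
$$
All constants depend only on $f_*$.

Put $\varphi=e^{\mu\Delta}f_0$. By Lemma 1 and the smoothing of the heat semigroup,
$$
\Big|\frac d{dt}(D^2v,D^2\varphi)\Big|=\big|-(D^2f,\Lambda D^2\varphi)+(R(f),\Delta^2\varphi)\big|\le C/\mu .
$$
Therefore
$$
\begin{aligned}
\|D^2v\|_2^2&=\|D^2f\|_2^2-\|D^2f_0\|_2^2-2(D^2v,D^2\varphi)-2\big(D^2v,D^2(f_0-\varphi)\big)\\
&\le Ct/\mu+2\|D^2v\|_2\,\|D^2(f_0-\varphi)\|_2 .
\end{aligned}
$$
This proves (22) on $[0,T_1]$.

Choose $\mu_0\le1$ with $\|(1-e^{\mu_0\Delta})D^2f_*\|_2\le\varepsilon/100$. For $\mu=\mu_0$, the first term on the right of (22) is at most $\varepsilon/25$ throughout $\mathcal U$. Choose $T\le1$ with $C\sqrt{T/\mu_0}\le\varepsilon/25$. For $t\le T$, (22) then strictly improves (23). By continuity, (23) holds on $[0,T]\cap[0,T^\sharp)$. Thus $T^\sharp>T$, and Lemma 9 gives (20). ∎

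## 6. Proofs of the theorems

The Poisson semigroup acts on $Y$, since its elements grow at most like $|x|^{1/2}$. It is a strongly continuous contraction for $[\cdot]$. Solutions can be restarted and concatenated, because
$$
f(t)=P_{t-s}f(s)+\big(h(t)-P_{t-s}h(s)\big).
$$

**Lemma 11.** Let $f_1,f_2$ be solutions on $[0,T]$ satisfying (21), with $[f_1(0)-f_2(0)]\le\varepsilon/4$. Then
$$
\sup_{[0,T]}\|h_1-h_2\|_2\le C(A,r,T)\,[f_1(0)-f_2(0)].
$$

*Proof.* Put $\psi=P_t(f_1(0)-f_2(0))$ and $g=h_1-h_2$. Then $f_1-(f_2+\psi)=g\in H^2$, and
$$
\partial_tg=\big\{-\Lambda g+R(f_1)-R(f_2+\psi)\big\}+\big\{R(f_2+\psi)-R(f_2)\big\}.
$$
Since $e_{f_2+\psi}(r)\le3\varepsilon/4$, Corollary 6 applies to the first bracket. Lemma 1 applies to the second. Thus
$$
\tfrac12\tfrac d{dt}\|g\|_2^2\le\kappa\|g\|_2^2+C[f_1(0)-f_2(0)]\,\|g\|_2 .
$$
As $g(0)=0$, Gronwall's inequality finishes the proof. ∎

**Lemma 12.** Let $f^n$ be solutions on $[0,T]$ with $[f_0^n-f_0]\to0$. Suppose they satisfy (20) and (21) uniformly, and (22) uniformly on some fixed initial interval. Then $h^n$ converges in $C([0,T];H^2)$ to a limit $h$. The function $f=P_tf_0+h$ is a solution and satisfies the same bounds.

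*Proof.* By Lemma 11, $(h^n)$ is Cauchy in $C([0,T];L^2)$. On $[\tau,T]$ it is bounded in $H^3$, by (20) and the smoothing of $P_t$. Hence it is Cauchy in $C([\tau,T];H^2)$ for every $\tau>0$.

For small $t$, (22) gives
$$
\|D^2h^n(t)\|_2\le2\|(1-e^{\mu\Delta})D^2f_0^n\|_2+C\sqrt{t/\mu}+\|(1-P_t)D^2f_0^n\|_2 .
$$
The set $\{D^2f_0^n\}$ is precompact in $L^2$. Choosing first $\mu$ and then $\tau$ small makes the right side arbitrarily small, uniformly in $n$ and $t\le\tau$. So $(h^n)$ is Cauchy in $C([0,T];H^2)$.

By Lemma 1, $R(f^n)\to R(f)$ in $C([0,T];L^2)$. The equation and the bounds pass to the limit. ∎

### Proof of Theorem A

*Uniqueness.* For any solution on $[0,T]$, the set $\{D^2f(t):0\le t\le T\}$ is compact in $L^2$. The functions $|D^2f(t)|^2$ are therefore uniformly integrable, so (21) holds for some $A$ and $r$. By Lemma 11, two solutions with the same datum coincide.

*Local existence and continuity.* Fix $f_*\in Y$, with $\mathcal U$ and $T$ as in Lemma 10. Approximate any $f_0\in\mathcal U$ by elements of $\mathcal U\cap C_c^\infty$. Lemmas 10 and 12 give a solution on $[0,T]$ satisfying (20)–(22), uniformly over $\mathcal U$. Applying Lemma 12 to these solutions shows that $f_0\mapsto h$ is continuous from $\mathcal U$ to $C([0,T];H^2)$. Interpolation with (20) gives $D^2f\in C((0,T];H^m)$ for all $m$.

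*The maximal solution.* Uniqueness and concatenation define the solution on $[0,T^*)$. For $T<T^*$, cover the compact trajectory $f([0,T])$ by finitely many balls $\mathcal U$ from Lemma 10. Let $T_0$ be the smallest of their existence times. Restarting at any point of the trajectory gives smoothness for all positive times. Iterating the local continuity statement over finitely many steps of length at most $T_0$ proves part 2. ∎

### Proof of Theorem B

Choose $f_0^n\in C_c^\infty$ with $[f_0^n-f_0]\to0$ and $\|D^2f_0^n\|_2<\varepsilon/2$. While $\|D^2f^n(t)\|_2\le\varepsilon$, the smooth solution is $(1,\infty)$-flat, so $\kappa=0$. By Lemma 9 and continuity, $\|D^2f^n(t)\|_2$ is nonincreasing throughout the lifespan. Hence $f^n$ is global.

On every $[0,T]$, the bounds (20) and (21) hold uniformly in $n$, with $r=\infty$. Lemma 10 supplies (22) near $t=0$. Lemma 12 therefore gives a solution on every $[0,T]$.

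For each $t>0$, we have $D^2f^n(t)\to D^2f(t)$ uniformly and $\delta f^n(t)\to\delta f(t)$ pointwise. Fatou's lemma and (19) give (2).

If two such data differ by an $L^2$ function, the difference of their solutions lies in $C_tH^2\cap C^1_tL^2$. Corollary 6 with $r=\infty$ shows that its $L^2$ norm is nonincreasing. ∎

### Proof of Theorem C

Suppose that $T^*<\infty$ and that the conclusion fails for some $r$. On compact time intervals, $|D^2f(t)|^2$ is uniformly integrable. After decreasing $r$, we may therefore assume
$$
\sup_{t<T^*}e_{f(t)}(r)<\varepsilon/2 .
$$
Choose $f_0^n\in C_c^\infty$ with $[f_0^n-f_0]\to0$ and $\|f_0^n\|_\infty\le\|f_0\|_\infty$. Fix $T<T^*$. By Theorem A and Lemma 8, for large $n$ we have $f^n\in C^1([0,T];H^\infty)$ and
$$
e_{f^n(t)}(r)\le\varepsilon,\qquad\|f^n(t)\|_\infty\le\|f_0\|_\infty\qquad(0\le t\le T).
$$

By the divergence theorem, the mean of $\nabla f^n$ over a disc of radius $r$ has norm at most $2\|f_0\|_\infty/r$. By (14), the root mean square of $\nabla f^n$ on any segment of length $r$ is at most $1+2\|f_0\|_\infty/r$. Any longer segment can be covered by subsegments of length $r$ with overlap at most two. So $f^n(t)$ is $(M,r)$-flat with
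$$
M=2+4\|f_0\|_\infty/r,
$$
independently of $n$ and $T$.

Apply Lemma 9, let $n\to\infty$, and then let $T\uparrow T^*$. We find that $[f(t)]$ and $\|D^3f(t)\|_2$ are bounded on $[T^*/2,T^*)$. On that interval, $h$ is bounded in $H^3$ and $\partial_th$ is bounded in $L^2$. Hence $h(t)$ converges in $H^2$ as $t\uparrow T^*$. Theorem A extends the solution past $T^*$, a contradiction. ∎
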